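# A Riemann–Hilbert classification of Harish-Chandra modules over quantized Kleinian singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible Harish-Chandra modules over every filtered quantization of every Kleinian singularity, for every anti-Poisson involution. The classification comes from an equivalence with modules over a multiplicative preprojective algebra, whose quiver is read off from the preimage of the fixed locus in the minimal resolution. The same method classifies all simple modules in types D and E. As an application, we obtain a complete invariant of the unipotent $(\mathfrak g,K)$-modules attached to any nilpotent orbit, with no hypothesis on the codimension of its boundary.

## 1. Introduction

### 1.1. The problem and earlier work

Let $V=\mathbb C^2$, let $\Gamma\subset SL(V)$ be finite, and let $X=V/\Gamma$. Hu [Hu1] classified the anti-Poisson involutions $\theta$ of $X$, proved that $X^\theta$ is reduced, and computed its preimage in the minimal resolution. Her motivation is the classification of Harish-Chandra (HC) modules over quantizations of $X$. This is the local problem that arises for unipotent representations when the boundary of a nilpotent orbit has codimension 2.

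The following was known about quantizations of $X$.

* The finite-dimensional simple modules were classified by Crawley-Boevey and Holland [CBHo]. HC bimodules were treated by Losev [L2].
* In type A, HC modules supported on the coordinate axes are generalized weight modules over generalized Weyl algebras; see [Ba, DGO].
* All simple modules were described by Block [Bl] in type $A_1$ and by Bavula [Ba] in type A. Hartwig [Ha] studied weight modules in type D.

To my knowledge, the HC modules were not classified for any involution in types D and E, nor for Hu's type I involution in type $A_n$, $n\ge2$.

For $(\mathfrak g,K)$-modules, Losev and Yu [LY] proved that a unipotent module is determined by its twisted local system when the boundary has codimension at least 4. For linear groups they also determined which local systems occur. Yu [Y] classified further special unipotent modules by passing to covers with no singularities in codimension 2. The extension of the method of [LY] to codimension 2 is raised as a problem in [Hu1, Hu2].

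### 1.2. Set-up

For a central element $c=\sum c_\gamma\gamma\in\mathbb C\Gamma$ with $c_1=1$, put
$$H_c=(\mathbb C\langle u,v\rangle\rtimes\Gamma)/(uv-vu-c).$$
Define a linear form on the representation ring $R(\Gamma)$ by $\lambda(\beta)=\operatorname{tr}(c|\beta)/|\Gamma|$. It equals 1 on the regular representation $\delta$. So it is determined by its restriction to the span $R_0$ of the nontrivial irreducibles, which is the ADE root lattice.

Put $A_\lambda=eH_ce$, where $e$ is the averaging idempotent. Every filtered quantization of $\mathbb C[X]$ is some $A_\lambda$, and as a quantization $A_\lambda$ depends only on the Weyl group orbit of $\lambda|_{R_0}$ [CBHo, L1]. The canonical quantization has $\lambda|_{R_0}=0$.

Let $Y\subset X$ be a reduced closed cone of dimension at most 1. Let $\mathrm{HC}(A_\lambda,Y)$ be the category of modules $M$ with a good filtration such that $I(Y)\operatorname{gr}M$ is finite-dimensional. For $\Gamma\neq1$, truncating the filtration makes $I(Y)\operatorname{gr}M=0$. Since $X^\theta$ is reduced, the case $Y=X^\theta$ gives the HC modules of [LY, §2.1]. Write $\overline{\mathrm{HC}}$ for the quotient by the finite-dimensional modules.

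**Until §5.3 we assume $-1\in\Gamma$, and we halve all degrees.** This excludes only type $A_{2k}$, which §5.3 reduces to the present case. The modules in [LY] also carry a $\mathbb Z/2$-grading. When $-1\in\Gamma$, this only gives two copies of our category.

Put $G=\Gamma/\{\pm1\}$, $P=\mathbb P(V)$ and $C=P/G\cong\mathbb P^1$. A point $a\in C$ corresponds to an irreducible conical curve $L_a\subset X$. Let $m_a$ be the order of the stabilizer in $G$ of a point over $a$. Put $S_Y=\{a:L_a\subset Y\}$. Fix a finite nonempty set $S\supset S_Y$ containing every $a$ with $m_a>1$.

The star-shaped quiver $Q_Y$ has

* a central vertex $\star$, also written $[a,0]$;
* vertices $[a,j]$ for $a\in S$ and $0<j<m_a$;
* a *frozen* vertex $[a,m_a]$ for each $a\in S_Y$;
* arrows $b_{a,j}:[a,j+1]\to[a,j]$.

The unfrozen vertices form the Dynkin diagram $\Delta$ of $X$. The whole graph is the dual graph of the preimage of $Y$ in the minimal resolution, and the frozen vertices are the noncompact components. For $Y=X^\theta$ it is the graph computed in [Hu1].

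Lemma 2 gives simple roots $\beta_i$ of $R_0$, indexed by $i\in\Delta$. Put $\lambda_i=\lambda(\beta_i)$ and $q_i=e^{2\pi\sqrt{-1}\lambda_i}$. Order $\mathbb C$ lexicographically, real part first. Using the Weyl group, **we assume $\lambda_i\succeq0$ for all $i$**.

Let $\Lambda$ be the path algebra of the double of $Q_Y$, with all $1+bb^*$ and $1+b^*b$ inverted, modulo
$$\prod_{a\in S}(1+b_{a,0}b_{a,0}^*)=q_\star,\qquad 1+b_{a,j}b_{a,j}^*=q_{a,j}(1+b_{a,j-1}^*b_{a,j-1})\quad(0<j<m_a).\tag{1}$$
Absent arrows are zero, and the product is taken in a fixed order. These are the multiplicative preprojective relations [CBS], imposed only at unfrozen vertices. Let $\Lambda\text{-mod}$ denote the category of finite-dimensional modules $E=(E_i)$.

### 1.3. Results

**Theorem A.** *For every $\lambda$ and $Y$ there is an equivalence*
$$\mathrm{HC}(A_\lambda,Y)\simeq\Lambda\text{-mod}\,\big/\,\{\text{modules supported on the vertices }i\in\Delta\text{ with }\lambda_i=0\}.$$
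*If $M$ corresponds to $E$, the multiplicity of $L_a$ in $\operatorname{gr}M$ is $\dim E_{a,m_a}$. If all these multiplicities vanish, then $\dim M=\sum\lambda_i\dim E_i$.*

Choose $\xi_{a,j}\in\mathbb C^\times$, $0\le j<m_a$, with $\xi_{a,j-1}/\xi_{a,j}=q_{a,j}$ and $\prod_a\xi_{a,0}=q_\star^{-1}$. Put $f_a(T)=\prod_j(T-\xi_{a,j})$ and
$$\mathsf H_Y=\mathbb C\langle T_a^{\pm1}:a\in S\rangle\Big/\Big(\prod_aT_a=1,\quad f_a(T_a)=0\text{ for }a\notin S_Y\Big).$$

**Theorem B.** *The infinite-dimensional irreducible objects of $\mathrm{HC}(A_\lambda,Y)$ are in bijection with the disjoint union of the following two sets.*

1. *Finite-dimensional simple $\mathsf H_Y$-modules on which some $f_a(T_a)$ is nonzero. The associated cycle is $\sum_a\operatorname{rk}f_a(T_a)\,[L_a]$.*
2. *Pairs $(a,\xi)$ with $a\in S_Y$ and $f_a(\xi)=0$. The associated cycle is $[L_a]$.*

If $S_Y\ne\emptyset$, eliminating one generator shows that $\mathsf H_Y$ is a free product of Laurent polynomial rings and algebras $\mathbb C[T]/(f_a)$. Hu's graphs give the following table. The rows for $A_{m-1}$ use §5.3. Her type III involution has $Y=\{0\}$, so it has no infinite-dimensional HC modules.

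| Singularity and involution | $m_a$ for $a\in S_Y$ | $\mathsf H_Y$ deforms the group algebra of |
|---|---|---|
| $A_{2m-1}$, I | $1,1$ | $\mathbb Z*\mathbb Z_m*\mathbb Z_m$ |
| $A_{2m-1}$, II | $m,m$ | $\mathbb Z$ |
| $A_{m-1}$, $m$ odd, I | $1$ | $\mathbb Z_m*\mathbb Z_m$ |
| $A_{m-1}$, $m$ odd, II | $m$ | $\mathbb Z_m$ |
| $D_n$, $n$ even, I | $2,2,n-2$ | $\mathbb Z*\mathbb Z$ |
| $D_n$, $n$ even, II | $1$ | $\mathbb Z_2*\mathbb Z_2*\mathbb Z_{n-2}$ |
| $D_n$, $n$ odd, I | $2,2$ | $\mathbb Z*\mathbb Z_{n-2}$ |
| $D_n$, $n$ odd, II | $1,n-2$ | $\mathbb Z*\mathbb Z_2*\mathbb Z_2$ |
| $E_6$, I | $2$ | $\mathbb Z_3*\mathbb Z_3$ |
| $E_6$, II | $1$ | $\mathbb Z_2*\mathbb Z_3*\mathbb Z_3$ |
| $E_7$ | $2,4$ | $\mathbb Z*\mathbb Z_3$ |
| $E_8$ | $2$ | $\mathbb Z_3*\mathbb Z_5$ |

Corollary 6 gives an exact root-theoretic criterion for the existence of an irreducible module with prescribed local monodromies, and the dimension of the family of such modules.

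The method also extends the theorems of Block and Bavula to types D and E.

**Theorem C.** *The simple $A_\lambda$-modules are in bijection with the disjoint union of*

1. *the simple $\mathbb C(t)\langle\partial_t\rangle$-modules, where $\mathbb C(t)=\mathbb C(C)$, with one rank-one module omitted if $\lambda_\star=0$;*
2. *the pairs $(a,j)$ with $a\in C$ and $0\le j<m_a$, with $(a,j-1)$ omitted whenever $\lambda_{a,j}=0$.*

Finally, **Theorem D** in §6 treats quantizations of arbitrary nilpotent orbits. It says that a HC module with full support is determined by its microlocalization to the open orbit together with actions of the algebras $e_Y\Lambda e_Y$ of the Kleinian slices. Here $e_Y$ is the sum of the frozen vertex idempotents. We do not determine which such data occur globally.

**Sources of the method.** The sheaf of algebras in §2 is a case of Etingof's global Cherednik algebra [E], and Proposition 1 is a rank-one form of the Dunkl embedding of [EGGO]. Crawley-Boevey related weighted projective lines to deformed preprojective algebras in [CB1]. The exponential substitution in Lemma 5 is the one used in [CB2]. The shape of Theorem A is suggested by the description of microlocal sheaves on nodal curves in [BK] and by the microlocal Riemann–Hilbert correspondence [CKNS]. Neither is used in the proof.

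## 2. Dunkl operators on the projective line

Fix numbers $\kappa_{a,j}$ for $a\in C$ and $j\in\mathbb Z/m_a$, zero for $a\notin S$. For $j\in\mathbb Z$ put
$$k_{a,j}=(j+\kappa_{a,j})/m_a,\qquad\text{so that}\qquad k_{a,j+m_a}=k_{a,j}+1.$$

Let $p\in P$ lie over $a$, and let $\ell_p$ be a linear form vanishing on the line $p$. The stabilizer $\Gamma_p$ is cyclic of order $2m_a$ and acts on $\ell_p$ by a faithful character $\chi_p$. Choose a local parameter $z$ at $p$ with character $\chi_p^2$. Let $\varepsilon_{p,i}\in\mathbb C\Gamma_p$ be the idempotent of $\chi_p^{-i}$. Put $\rho_p=\sum_j\kappa_{a,j}\varepsilon_{p,2j}$, regarded in $\mathbb CG_p$. Thus $\rho_p$ acts on $z^{-j}$ by $\kappa_{a,j}$.

Let $U\subset P$ be a $G$-stable affine open set. A *Dunkl operator* on $U$ is an operator $D=\tau+\sum_{g\in G}\phi_gg$ on $\mathbb C(P)$, where $\tau$ is a regular vector field on $U$, the $\phi_g$ are rational functions, and
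$$\sum_g\phi_gg+\frac{\tau(z)}z\rho_p$$
has coefficients regular at $p$, for every $p\in U$. Every $\tau$ is the symbol of a Dunkl operator, unique modulo $\mathcal O(U)\rtimes G$. Dunkl operators are stable under conjugation by $G$. Also $[D,\mathcal O(U)]\subset\mathcal O(U)\rtimes G$, because $g(\phi)-\phi$ vanishes at the fixed points of $g$.

Let $\mathcal H$ be the sheaf of algebras on $C$ generated by $\mathcal O_P\rtimes G$ and the Dunkl operators. Where $\tau$ generates $T_P$, the remarks above give $\mathcal H=\bigoplus_n(\mathcal O_P\rtimes G)D^n$. Hence, for the order filtration,
$$\operatorname{gr}\mathcal H=\mathcal O_{T^*P}\rtimes G.$$
All $\mathcal H$-modules will be quasi-coherent, and we regard them as equivariant sheaves on $P$.

Let $\mu:T^*P\to V/\{\pm1\}\to X$ be the standard proper map. It contracts the zero section and maps $T_p^*P$ onto $L_a$. Away from the zero section it is the quotient by a free action of $G$.

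**Proposition 1.** *For every $c$ one can choose $\kappa$ so that:*

*(a) for each $\mathcal H$-module $\mathcal M$, the action of $\Gamma$ on $\mathcal M\oplus\mathcal M(-1)$ extends to $H_c$;*

*(b) there is a filtered isomorphism $A_\lambda\cong eH^0(\mathcal H)e$ whose associated graded is $\mu^*$.*

*Proof.* Let $\mathbb K_d$ be the space of rational functions on $V$ that are homogeneous of degree $d$. Define maps $\mathbb K_0\to\mathbb K_{-1}$ by
$$D_u=\partial_u-\sum_p\frac{\partial_u\ell_p}{\ell_p}\rho_p,\qquad D_v=\partial_v-\sum_p\frac{\partial_v\ell_p}{\ell_p}\rho_p.$$
If $s$ is a local section of $\mathcal O(1)$, then $sD_u$ and $sD_v$ are Dunkl operators. Euler's identity gives
$$uD_u+vD_v=-\sum_p\rho_p\ \text{ on }\mathbb K_0,\qquad D_uu+D_vv=1-\sum_p\ell_p^{-1}\rho_p\ell_p\ \text{ on }\mathbb K_{-1}.$$

Let the generators $u,v$ act on $\mathbb K_{-1}$ by multiplication, and on $\mathbb K_0$ by $2D_v$ and $-2D_u$. This assignment is $\Gamma$-equivariant. The commutator $uv-vu$ then acts on $\mathbb K_0\oplus\mathbb K_{-1}$ as
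$$c=2e_-+2\sum_p\sum_j\kappa_{a,j}(\varepsilon_{p,2j}-\varepsilon_{p,2j+1}),\tag{2}$$
where $e_\pm$ are the idempotents of the subgroup $\{\pm1\}$. This element is central and has $c_1=1$.

We check that every $c$ arises. For $\gamma\in\Gamma_p$, let $r_p(\gamma)$ be the coefficient of its image in $\rho_p\in\mathbb CG_p$. The point $p$ contributes $(1-\chi_p(\gamma))r_p(\gamma)$ to $c_\gamma$. If $\gamma\neq\pm1$ has fixed points $p,p'$ and $\eta=\chi_p(\gamma)$, then
$$c_{\pm\gamma}=(1\mp\eta)r_p(\gamma)+(1\mp\eta^{-1})r_{p'}(\gamma).$$
This system has determinant $2(\eta^{-1}-\eta)\ne0$. It therefore has a unique solution, which is equivariant by uniqueness. The remaining equation $c_{-1}=-1+2\sum_pr_p(1)$ can be solved because $S\neq\emptyset$.

After a local trivialization of $\mathcal O(1)$, the relations just verified are identities in $\mathcal H$. This proves (a).

The algebra $e_+H_ce_+$ is generated by $G$ and the quadratic monomials, which act on $\mathbb K_0$ by global Dunkl operators. We get a filtered map $e_+H_ce_+\to H^0(\mathcal H)$. The composite
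$$\mathbb C[V]^{\pm1}\rtimes G\longrightarrow\operatorname{gr}H^0(\mathcal H)\hookrightarrow\mathbb C[T^*P]\rtimes G$$
sends $u^2,uv,v^2$ to the symbols of $2u\partial_v,-2u\partial_u,-2v\partial_u$. This is the standard isomorphism. So the filtered map is an isomorphism, and (b) follows. ∎

Fix such a $\kappa$. For a $G$-equivariant coherent sheaf $\mathcal E$ on $P$, put
$$\operatorname{cl}\mathcal E=\sum_i(-1)^i\big[H^i(P,\mathcal E\oplus\mathcal E(-1))\big]\in R(\Gamma).$$
The structure sheaf of a free orbit has class $\delta$. Let $\mathcal S_\star$ be the ideal sheaf of a free orbit. Let $\mathcal S_{a,j}$ be the equivariant sheaf induced from $z^{-j}\mathcal O_p/z^{1-j}\mathcal O_p$.

**Lemma 2.** *The map $\operatorname{cl}$ identifies $K^G(P)$, with its symmetrized Euler form, with the affine root lattice $R(\Gamma)$. The elements $\beta_i=-\operatorname{cl}\mathcal S_i$, $i\in\Delta$, form a system of simple roots of $R_0$, and*
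$$\lambda_\star=1-\sum_ak_{a,0},\qquad\lambda_{a,j}=k_{a,j-1}-k_{a,j}.\tag{3}$$
*If $\mathcal E$ is an $\mathcal O$-coherent $\mathcal H$-module and $\operatorname{cl}\mathcal E=\nu\delta-\sum d_i\beta_i$, then $d_\star=\operatorname{rk}\mathcal E$ and*
$$\dim H^0(\mathcal E)^G-\dim H^1(\mathcal E)^G=\nu=\sum d_i\lambda_i.\tag{4}$$

*Proof.* The group $K^G(P)$ has a basis consisting of $[W\otimes\mathcal O]$ for even irreducibles $W$ and $-[W\otimes\mathcal O(-1)]$ for odd ones. The map $\operatorname{cl}$ sends each of these to $W$. In this basis the symmetrized Euler form is the Cartan matrix of the McKay graph.

The $\mathcal S_i$ and a free orbit generate $K^G(P)$. The $\mathcal S_i$ have no invariant cohomology, so $\beta_i\in R_0$. There are no maps between distinct $\mathcal S_i$. The only nonzero extension groups among them are $\operatorname{Ext}^1(\mathcal S_{a,j},\mathcal S_{a,j-1})=\mathbb C$ for $j>1$ and $\operatorname{Ext}^1(\mathcal S_{a,1},\mathcal S_\star)=\mathbb C$. So the $\beta_i$ form a basis of $R_0$ whose Gram matrix is the Cartan matrix of $\Delta$.

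The class $\operatorname{cl}\mathcal O$ is the trivial representation, so (2) gives $\lambda(\operatorname{cl}\mathcal O)=\sum_ak_{a,0}$. This proves the first formula in (3).

Next, $\operatorname{cl}\mathcal S_{a,j}=\operatorname{Ind}_{\Gamma_p}^\Gamma(\chi_p^{-2j}+\chi_p^{1-2j})$. Hence
$$\lambda(\operatorname{cl}\mathcal S_{a,j})=\frac1{2m_a}\sum_{\gamma\in\Gamma_p}c_\gamma\,\chi_p(\gamma)^{-2j}(1+\chi_p(\gamma)).$$
In (2), the term $2e_-$ contributes $1/m_a$, and the point $p$ contributes $(\kappa_{a,j}-\kappa_{a,j-1})/m_a$. For any other point, the contributions of $\gamma$ and $-\gamma$ cancel, since
$$(1-\eta^{-1})(1+\eta)+(1+\eta^{-1})(1-\eta)=0.$$
This proves the second formula.

The first equality in (4) compares multiplicities of the trivial representation. By Proposition 1(a), $c$ acts as a commutator on the finite-dimensional spaces $H^i(\mathcal E\oplus\mathcal E(-1))$. So $\lambda(\operatorname{cl}\mathcal E)=0$, which is the second equality. ∎

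By (3) we may take $\xi_{a,j}=e^{2\pi\sqrt{-1}k_{a,j}}$. Other choices only rescale the $T_a$.

## 3. Localization

Put $\mathsf{Sec}\,\mathcal M=H^0(P,\mathcal M)^G$. Its left adjoint is $\mathsf{Loc}\,M=\mathcal He\otimes_{A_\lambda}M$.

**Proposition 3.** *The functor $\mathsf{Sec}$ is exact, and the unit $M\to\mathsf{Sec}\,\mathsf{Loc}\,M$ is an isomorphism.*

*Proof.* The second claim follows from the first by taking a free presentation. For the first, it suffices to prove $H^1(\mathcal M)^G=0$ for every coherent $\mathcal H$-module $\mathcal M$.

If $\mathcal K\subset\mathcal M$ is a $G$-stable $\mathcal O$-submodule, Dunkl operators induce an $\mathcal O$-linear map $T_P\otimes\mathcal K\to\mathcal M/\mathcal K$. Since $T_P=\mathcal O(2)$, we obtain:
$$\text{if }\operatorname{Hom}_{\mathcal O}(\mathcal K,(\mathcal M/\mathcal K)(-2))=0,\text{ then }\mathcal K\text{ is an }\mathcal H\text{-submodule.}\tag{5}$$

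First suppose $\mathcal M=W\otimes\mathcal O(k)$, with $W$ a finite-dimensional $\Gamma$-module and $k\le-2$. By (5) we may assume that $W$ is irreducible. Then $\operatorname{cl}\mathcal M=\nu\delta-\beta$ has norm 2, so $\beta$ is a root. It is positive, because its coefficient at $\star$ is $\operatorname{rk}\mathcal M$. By (4),
$$-\dim H^1(\mathcal M)^G=\lambda(\beta)\succeq0.$$
So $H^1(\mathcal M)^G=0$.

Now let $\mathcal M$ be generated by a $G$-stable $\mathcal O$-coherent subsheaf $F$. It has a filtration whose $n$-th graded piece is a quotient of $F(2n)$. So $H^1(\mathcal M(r))$ is finite-dimensional for all $r$ and vanishes for $r\gg0$. We use induction on $\dim H^1(\mathcal M)$.

Suppose $H^1(\mathcal M)\ne0$, and let $r\geq0$ be maximal with $W:=H^1(\mathcal M(r))\neq0$. Serre duality extends to quasi-coherent sheaves by passage to the limit, and gives $W^*=\operatorname{Hom}_{\mathcal O}(\mathcal M,\mathcal O(-r-2))$. So there is an equivariant evaluation map
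$$\mathcal M\to\mathcal E:=W\otimes\mathcal O(-r-2).$$

For any quasi-coherent $\mathcal F$, the resolution of the diagonal of $P$ gives an exact sequence
$$H^0(\mathcal F)\otimes\mathcal O\to\mathcal F\to H^1(\mathcal F(-1))\otimes\mathcal O(-1).$$
Since $H^1(\mathcal M(r+1))=0$, the sheaf $\mathcal M(r+2)$ is globally generated. Thus every nonzero map $\mathcal M(r+2)\to\mathcal O$ is nonzero on global sections. It follows that $H^0(\mathcal M(r+2))\to W$ is onto, so $\mathcal M\to\mathcal E$ is a split surjection of $\mathcal O$-modules.

Its kernel $\mathcal K$ is an $\mathcal O$-direct summand of $\mathcal M$, so
$$\operatorname{Hom}_{\mathcal O}(\mathcal K,\mathcal O(-r-4))\subset H^1(\mathcal M(r+2))^*=0.$$
By (5), $\mathcal K$ is an $\mathcal H$-submodule. The sequence $0\to H^1(\mathcal K)\to H^1(\mathcal M)\to H^1(\mathcal E)\to0$ is exact and $H^1(\mathcal E)\ne0$. Induction applies to $\mathcal K$, and the first case applies to $\mathcal E$. ∎

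Let $Z\subset T^*P$ be the union of the zero section and the fibres over $S_Y$. Its ideal $I_Z$ is generated by the vector fields vanishing over $S_Y$. A *lattice* in $\mathcal M$ is a $G$-stable, $\mathcal O$-coherent generating subsheaf that is preserved by all Dunkl operators whose symbols vanish over $S_Y$. Let $\mathrm{Reg}(Y)$ be the category of $\mathcal H$-modules that have a lattice.

A lattice generates a good filtration with $I_Z\operatorname{gr}\mathcal M=0$. Conversely, suppose $I_Z\operatorname{gr}\mathcal M$ is supported on the zero section for some good filtration $F_n$. Then it vanishes in high degrees, so $F_n$ is a lattice for $n\gg0$. In particular, $\mathrm{Reg}(Y)$ is closed under subquotients.

**Proposition 4.** *The functor $\mathsf{Sec}$ induces an equivalence*
$$\mathrm{Reg}(Y)/\ker\mathsf{Sec}\simeq\mathrm{HC}(A_\lambda,Y).$$
*The multiplicity of $L_a$ in $\operatorname{gr}\mathsf{Sec}\,\mathcal M$ equals that of $T_p^*P$ in $\operatorname{gr}\mathcal M$. For any coherent $\mathcal H$-module $\mathcal M$, the space $\mathsf{Sec}\,\mathcal M$ is finite-dimensional if and only if $\mathcal M$ is $\mathcal O$-coherent.*

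*Proof.* Let $F_n$ be a good filtration of a coherent module. For $n\gg0$ we have $H^1(\operatorname{gr}_n\mathcal M)=0$. So the maps $H^1(F_{n-1})\to H^1(F_n)$ are eventually surjective, and hence eventually bijective. Therefore the inclusion
$$\operatorname{gr}\mathsf{Sec}\,\mathcal M\subset(\mu_*\operatorname{gr}\mathcal M)^G$$
is an equality in high degrees. The map $\mu$ is proper, and is a $G$-torsor away from the zero section. This gives the last two claims, and shows that $\mathsf{Sec}$ maps $\mathrm{Reg}(Y)$ to $\mathrm{HC}(A_\lambda,Y)$.

If $M$ is a HC module, $\operatorname{gr}\mathsf{Loc}\,M$ is a quotient of $\mu^*\operatorname{gr}M$. Away from the zero section $\mu$ is étale, so there $I(Y)$ generates $I_Z$. Hence $\mathsf{Loc}\,M\in\mathrm{Reg}(Y)$.

By Proposition 3, the kernel and cokernel of $\mathsf{Loc}\,\mathsf{Sec}\,\mathcal M\to\mathcal M$ are killed by $\mathsf{Sec}$. So the two functors induce inverse equivalences. ∎

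## 4. The Riemann–Hilbert correspondence

### 4.1. The local problem

Fix $p$ over $a$, and omit $a$ from the notation. Let $t$ be a local parameter at $a$, and put $z=t^{1/m}$. The module $\hat{\mathcal O}_p\otimes\mathcal M$ is acted on by the algebra $\hat H$ generated by $\mathbb C[[z]]$, $G_p$ and
$$D=\tfrac1m(\partial_z-z^{-1}\rho_p).$$
This algebra contains $h=t\partial_t=zD+\rho_p/m$. Let $H\subset\hat H$ be generated by $z$, $D$ and $G_p$.

Call an $\hat H$-module $\hat N$ *regular* if it is generated by a finitely generated $\mathbb C[[z]]$-submodule stable under $G_p$ and $h$. It is then a union of such submodules $F$. For large $n$, the eigenvalues of $h$ on $z^nF/z^{n+1}F$ are a fixed finite set shifted by $n/m$. So the generalized eigenspaces of $h$ on $F/z^nF$ stabilize, and $F=\mathbb C[[z]]\otimes_{\mathbb C[z]}F^{\rm fin}$, where $F^{\rm fin}$ is the space of $h$-finite vectors.

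Consequently $\hat N\mapsto N=\hat N^{\rm fin}$ is an equivalence from regular $\hat H$-modules to finitely generated $H$-modules on which $h$ is locally finite. Its inverse is $\mathbb C[[z]]\otimes_{\mathbb C[z]}-$. The generalized eigenspaces of $h$ on $N$ are finite-dimensional, because $H$ is spanned by the spaces $z^i\mathbb C[h]G_p$ and $D^i\mathbb C[h]G_p$.

**Lemma 5.** *Regular $\hat H$-modules are equivalent to the following data: finite-dimensional spaces $E_0,\dots,E_m$, an automorphism $T$ of each, and maps $b_j:E_{j+1}\to E_j$ and $b_j^*:E_j\to E_{j+1}$ satisfying*
$$1+b_jb_j^*=\xi_j^{-1}T\ \text{ on }E_j,\qquad 1+b_j^*b_j=\xi_j^{-1}T\ \text{ on }E_{j+1}.\tag{6}$$
*Here $(E_0,T)$ is the space of flat sections of $\hat N[z^{-1}]^{G_p}$ with its clockwise monodromy. The multiplicity of the cotangent fibre in $\operatorname{gr}\hat N$ is $\dim E_m$, and $\hat N$ is finite over $\mathbb C[[z]]$ if and only if $E_m=0$.*

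*Proof.* For $n\in\mathbb Z$ put $N_n=\varepsilon_{p,2n}N$, and let $x$ act on $N_n$ by $h+n/m$. The maps $D:N_n\to N_{n+1}$ and $z:N_{n+1}\to N_n$ commute with $x$, and
$$zD=x-k_n\ \text{ on }N_n,\qquad Dz=x-k_n\ \text{ on }N_{n+1}.\tag{7}$$

Fix a set of representatives $s$ for $\mathbb C/\mathbb Z$. Let $N^s_n$ be the generalized $s$-eigenspace of $x$ on $N_n$. Then $N=\bigoplus_s\bigoplus_{n\in\mathbb Z}N_n^s$. So it suffices to classify, for each $s$, the chains $(N_n^s)_{n\in\mathbb Z}$ of finite-dimensional spaces satisfying (7), with $x-s$ nilpotent. Both maps on the edge $n$, which joins $n$ to $n+1$, are invertible unless $k_n=s$. In particular, every such chain is a finitely generated module.

For $0\le j<m$, let $r_j$ be the integer with
$$k_j+r_j-1\prec s\preceq k_j+r_j,$$
and put $n_j=j+mr_j$. By (3) and our normalization of $\lambda$, we have $k_0\succeq\dots\succeq k_{m-1}$. Therefore
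$$n_0<n_1<\dots<n_{m-1}.$$
Every other edge is invertible. Contract those edges using $z$. No information is lost, because on them $D=z^{-1}(x-k_n)$. We obtain spaces $E_0,\dots,E_m$, with $E_0=N_n^s$ for $n\le n_0$ and $E_m=N_n^s$ for $n>n_{m-1}$.

Let $\varphi(w)=(e^{2\pi\sqrt{-1}w}-1)/w$. On the edge $n_j$ put
$$b_j=z,\qquad b_j^*=D\,\varphi(x-k_{n_j}),\qquad\text{and let}\quad T=e^{2\pi\sqrt{-1}x}.$$
The operator $\varphi(x-k_{n_j})$ is invertible, because $s-k_{n_j}$ is not a nonzero integer. So (7) is equivalent to (6). Conversely, (6) forces $T$ to commute with all the maps. We decompose by the eigenvalues of $T$ and recover $2\pi\sqrt{-1}\,x$ as its logarithm. This proves the equivalence.

Inverting $z$ replaces every $N_n^s$ by $E_0$. Thus $N[z^{-1}]^{G_p}=E_0\otimes\mathbb C[t^{\pm1}]$, with $t\partial_t$ acting on $E_0$ by $x$. Its flat sections are $t^{-x}E_0$, with clockwise monodromy $T$. Finally, for $n\gg0$ the spaces $\bigoplus_s\bigoplus_{n'\le n}N^s_{n'}$ form a good filtration with graded pieces $E_m$. This gives the last assertions. ∎

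### 4.2. Proof of Theorem A

Over $C\setminus S$ the group $G$ acts freely and $\rho_p=0$. There an $\mathcal H$-module is the same as a $\mathcal D$-module on $C\setminus S$.

By formal gluing [St], a quasi-coherent sheaf on $C$ is equivalent to its restriction to $C\setminus S$, its pullbacks to the formal discs at $S$, and identifications over the punctured discs. Its sections are recovered as a fibre product. So compatible actions of Dunkl operators glue, and so do lattices. Hence an object of $\mathrm{Reg}(Y)$ consists of

* a vector bundle with connection on $C\setminus S$;
* a regular module $\hat N_a$ for each $a\in S$, finite over $\mathbb C[[z]]$ if $a\notin S_Y$;
* identifications of the connections over the punctured discs.

The connection then has regular singularities. By Deligne's theorem [De], it is equivalent to a space $E_\star$ with clockwise monodromies $T_a$ satisfying $\prod T_a=1$. By Lemma 5, the remaining data are chains (6) starting at $(E_\star,T_a)$, with $E_{a,m_a}=0$ for $a\notin S_Y$. Eliminating $T$ from (6) and using (3) gives exactly (1). Thus
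$$\mathrm{Reg}(Y)\simeq\Lambda\text{-mod}.$$
The statement on multiplicities follows from Proposition 4 and Lemma 5.

It remains to find $\ker\mathsf{Sec}$. By Proposition 4 we may assume that $\mathcal M$ is $\mathcal O$-coherent, that is, that the frozen spaces vanish. Write $\operatorname{cl}\mathcal M=\nu\delta-\sum d_i\beta_i$, and put $d_{a,m_a}=0$. For $0\le j<m_a$ consider
$$\iota_j=\dim\operatorname{coker}-\dim\ker\quad\text{of}\quad z:\hat N_{j+1}\to\hat N_j.$$
This is additive on $K^G(P)$. Evaluating it on the $\mathcal S_i$ and on a free orbit gives $\iota_j=d_{a,j}-d_{a,j+1}$.

On the other hand, in each chain of Lemma 5, the edge $n_j$ is the only possibly noninvertible edge congruent to $j$ modulo $m$. So $\iota_j=\dim E_{a,j}-\dim E_{a,j+1}$. Hence $d_i=\dim E_i$ for all $i$.

By (4) and the vanishing of $H^1(\mathcal M)^G$, we get $\dim\mathsf{Sec}\,\mathcal M=\sum\lambda_i\dim E_i$. Since all $\lambda_i\succeq0$, this is zero exactly when $E$ is supported where $\lambda_i=0$. Proposition 4 completes the proof. ∎

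The functor $E\mapsto e_YE$ is a Serre quotient functor. So Theorem A gives a fully faithful exact functor
$$\Phi:\overline{\mathrm{HC}}(A_\lambda,Y)\to e_Y\Lambda e_Y\text{-mod},\qquad\Phi(M)=\bigoplus_{a\in S_Y}E_{a,m_a}.\tag{8}$$

## 5. Irreducible modules

### 5.1. Proof of Theorem B

By Theorem A we must list the simple $\Lambda$-modules with a nonzero frozen space.

Suppose $E$ is simple and $E_\star\ne0$. By (6), the images of the maps $b^*_{a,j-1}\cdots b^*_{a,0}$, together with $E_\star$, form a submodule. The kernels of the maps $b_{a,0}\cdots b_{a,j-1}$ form a submodule that vanishes at $\star$. So all $b^*$ are surjective, all $b$ are injective, and
$$E_{a,j}=\operatorname{im}\prod_{i<j}(T_a-\xi_{a,i})\subset E_\star.\tag{9}$$
Conversely, (9) defines a $\Lambda$-module from any finite-dimensional $\mathsf H_Y$-module $E_\star$, and it is simple exactly when $E_\star$ is. This gives the first set.

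Suppose $E$ is simple and $E_\star=0$. Then $E$ is supported on one leg. Let $[a,j+1]$ be the first vertex of its support. There $T=\xi_{a,j}$, by (6). The same argument with images and kernels shows that $E_{a,i}$ is one-dimensional for $j<i\le j'$ and zero otherwise. Here $j'$ is the next index with $\xi_{a,j'}=\xi_{a,j}$, or $j'=m_a$ if there is none. For each $j$ there is exactly one such chain. Its frozen space is nonzero exactly when $j$ is the last occurrence of the root $\xi_{a,j}$ of $f_a$. This gives the second set. ∎

Call $T|_{E_{a,m_a}}$ the *microlocal monodromy* along $L_a$. Lemma 7 justifies the name. By (9), prescribing the dimension vector and the classes of the microlocal monodromies amounts to prescribing the conjugacy classes of all the $T_a$.

Fix such conjugacy classes, with $f_a(T_a)=0$ for $a\notin S_Y$ and some $f_a(T_a)\ne0$. For $a\in S_Y$, extend the list $\xi_{a,j}$ until $\prod_j(T_a-\xi_{a,j})=0$, and adjust the leg to have one vertex $[a,j]$ for each entry. On this star put
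$$d_{a,j}=\operatorname{rk}\prod_{i<j}(T_a-\xi_{a,i}),\qquad q_{a,j}=\xi_{a,j-1}/\xi_{a,j}.$$
Write $q^d=\prod q_i^{d_i}$ and $\mathsf p(d)=1-\frac12(d,d)$, using the Cartan form of the star.

**Corollary 6.** *An irreducible HC module with these conjugacy classes exists if and only if $d$ is a positive root, $q^d=1$, and $\mathsf p(d)>\sum_l\mathsf p(d^{(l)})$ for every decomposition of $d$ into at least two positive roots with $q^{d^{(l)}}=1$. These modules are then parametrized by a smooth variety of dimension $2\mathsf p(d)$.*

*Proof.* By Theorem B, the modules correspond to irreducible solutions of $\prod T_a=1$ in the given classes. This is the Deligne–Simpson problem. Sufficiency of the criterion and the dimension statement are proved in [CBS]. Necessity is [CBHu, Theorem 1.1]; see also [Sh]. ∎

**Example.** Take the canonical quantization in type $E_8$. Then $\mathsf H_Y=\mathbb C\langle x,y\rangle/(x^3,y^5)$. Let
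$$d=(15;\ 12,9,6,3;\ 10,5;\ 8,1)$$
be Hu's vector of multiplicities, and take the unipotent classes with these ranks. The vector $d$ is orthogonal to $\Delta$ and has $(d,d)=-6$. So it lies in the fundamental region and is a root with $\mathsf p(d)=4$.

Any decomposition of $d$ consists of roots of $\Delta$, with some sum $\beta\ne0$, and the root $d-\beta$. We have $\mathsf p(d-\beta)=4-\frac12(\beta,\beta)<4$. Hence there is an 8-dimensional family of irreducible HC modules, all of multiplicity one and all with the same microlocal monodromy.

### 5.2. Proof of Theorem C

By Proposition 3, simple $A_\lambda$-modules correspond to simple $\mathcal H$-modules not killed by $\mathsf{Sec}$. Those that are killed were found in §4.2. There is one for each $i$ with $\lambda_i=0$, and they account for the omissions. A simple $\mathcal H$-module is either torsion-free over $\mathcal O$ or supported over one point $a$.

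In the second case it is generated locally by a $G_p$-eigenvector killed by $z$. By (7), this is an eigenvector of $h$. So the module is regular with $E_0=0$, and the chains in §5.1 give exactly $m_a$ possibilities.

By Galois descent, the generic stalk of $\mathcal H$ is Morita equivalent to $\mathbb C(t)\langle\partial_t\rangle$. A simple torsion-free module has a simple generic stalk. It remains to show that each simple module $\mathcal V$ over the generic stalk contains exactly one simple $\mathcal H$-submodule. Any two nonzero submodules have torsion cokernels, so they intersect. This gives uniqueness.

The module $\mathcal V$ is finite-dimensional over $\mathbb C(t)$. So its coherent submodules have characteristic varieties of dimension at most 1. Choose a nonzero coherent submodule $\mathcal M$ for which the total multiplicity of the one-dimensional components is minimal. Then every proper quotient of $\mathcal M$ is a finite-dimensional torsion sheaf.

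Locally such a quotient has $E_0=E_m=0$. It is therefore supported at the finitely many points with $m>1$, and $N_n^s=0$ unless $n_0<n\le n_{m-1}$. The difference $n_{m-1}-n_0$ is bounded independently of $s$. So all these quotients are killed by fixed powers of $z$ and $D$. Since $\mathcal M$ is locally finitely generated, their dimensions are bounded. The kernel of a proper quotient of maximal dimension is simple. ∎

### 5.3. Groups of odd order

Let $\Gamma$ have odd order $m$. The quantization is graded by parity, $A=A_{\bar0}\oplus A_{\bar1}$, and HC modules are $\mathbb Z/2$-graded, as in [LY]. The algebra $A_{\bar0}$ is the quantization of $V/(\Gamma\times\{\pm1\})$ with the same element $c$.

The exact functor $M\mapsto M_{\bar0}$ has the left adjoint $A\otimes_{A_{\bar0}}-$, and the unit is an isomorphism. Both functors preserve the HC condition, because $X\to X/\{\pm1\}$ is finite and is étale away from the origin. If $M_{\bar0}=0$, then $A_{\bar1}$ kills $M$. Since $\operatorname{gr}A_{\bar1}$ contains $u^m$ and $v^m$, such a HC module is finite-dimensional. Hence
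$$\overline{\mathrm{HC}}(A,Y)\simeq\overline{\mathrm{HC}}(A_{\bar0},Y/\{\pm1\}).$$
So Theorem B, Corollary 6 and the functor (8) apply to $A$, with the quiver and parameters of $A_{\bar0}$. Together with the finite-dimensional classification of [CBHo], this classifies the irreducible HC modules in all types.

## 6. Application to $(\mathfrak g,K)$-modules

### 6.1. The frozen spaces are microlocal

Assume again that $-1\in\Gamma$, and write $A=A_\lambda$. Let $a\in S_Y$, and choose a coordinate $t$ on $C$ vanishing at $a$. Choose a homogeneous $\psi_a\in\mathbb C[X]$ of positive degree that is nonzero on $L_a$ and vanishes on $L_{a'}$ for every other $a'\in S\cup\{t=\infty\}$.

Let $A_{(a)}$ and $M_{(a)}$ be the microlocalizations at $\psi_a$. They are complete filtered objects, and $\operatorname{gr}M_{(a)}=(\operatorname{gr}M)[\psi_a^{-1}]$.

**Lemma 7.** *Let $M,M'$ be HC modules. A collection of $A_{(a)}$-linear maps $\phi_a:M_{(a)}\to M'_{(a)}$, $a\in S_Y$, induces a linear map $\Phi(\phi):\Phi(M)\to\Phi(M')$ commuting with the microlocal monodromies. The collection comes from a morphism in $\overline{\mathrm{HC}}$ if and only if $\Phi(\phi)$ is $e_Y\Lambda e_Y$-linear.*

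*Proof.* Write $M=\mathsf{Sec}\,\mathcal M$, and let $U\subset P$ be the locus $\psi_a\ne0$. The map $\mu$ identifies $(T^*U\setminus U)/G$ with $\{\psi_a\ne0\}\subset X$. So $A_{(a)}$ and $M_{(a)}$ are also the microlocalizations of $e\mathcal H(U)e$ and $e\mathcal M(U)$. In particular, $t$ and $h=t\partial_t$ lie in $A_{(a)}$.

The function $t$ kills $\operatorname{gr}M_{(a)}$. So the map $e\mathcal M(U)\to M_{(a)}$ extends to a filtered map $\hat N_0\to M_{(a)}$. For $n$ large, it is an isomorphism on the quotients by the $n$-th filtration terms.

The operator $h$ preserves both filtrations. Its eigenvalues on $\operatorname{gr}_{n'}M_{(a)}$ are $-n'/m+O(1)$. By completeness, $h-\sigma$ is invertible on the $n$-th filtration term of either module when $\operatorname{Re}\sigma\ll0$. Thus the two modules have the same generalized eigenspaces for such $\sigma$. These eigenspaces generate $M_{(a)}$, because their symbols span its associated graded in high degrees.

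By Lemma 5, $E_{a,m}=\bigoplus_sN^s_{rm}$ for $r\gg0$. This is the sum of the generalized eigenspaces of $h$ with eigenvalues $s-r$, and different $r$ are identified by powers of $t$. So $\phi_a$ induces a map on $E_{a,m}$ that commutes with $T$, and $\phi_a$ is determined by this map. The last assertion now follows from the full faithfulness of (8). ∎

### 6.2. Nilpotent orbits

Let $\mathbf G$ be semisimple with Lie algebra $\mathfrak g$, and let $K\subset\mathbf G$ be a connected symmetric subgroup. Let $\mathbb O\subset\mathfrak g^*$ be **any** nilpotent orbit. Put $\mathbf X=\operatorname{Spec}\mathbb C[\mathbb O]$, and let $\mathbf A$ be any filtered quantization of $\mathbb C[\mathbf X]$.

Let $\overline{\mathrm{HC}}(\mathbf A,K)$ be the category of finitely generated $K$-equivariant $\mathbf A$-modules, modulo those supported outside $\mathbb O$. For the canonical quantization, its simple objects are the unipotent modules of [Hu1].

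Let $\mathbf Y\subset\mathbf X$ be the closure of $\mathbb O\cap\mathfrak k^\perp$. It is equidimensional and has finitely many $K$-orbits. Choose a point $y$ in each $K$-orbit of codimension 1. The $\mathbf G$-orbit of $y$ has codimension 2, so the Slodowy slice $X_y\subset\mathbf X$ at $y$ is a Kleinian singularity. Its Kazhdan grading is the standard grading. Indeed, by Kronheimer's construction [Kr], $X_y\setminus\{y\}$ is a four-dimensional hyperkähler cone, and such a cone is flat. Put $Y_y=\mathbf Y\cap X_y$.

We use two constructions from [L3, §6.1] and [LY].

**Microlocalization.** A $K$-stable good filtration on $M$ gives a Rees module $M_\hbar$, which microlocalizes to a sheaf on $\mathbf X$. Let $M|_{\mathbb O}$ be its restriction to $\mathbb O$, with $\hbar$ inverted and with its $K\times\mathbb C^\times$-equivariant structure. This is an exact functor of $M$. The sheaf $(\operatorname{gr}M)|_{\mathbb O}$ is a vector bundle on the smooth variety $\mathbb O\cap\mathfrak k^\perp$. It is the twisted local system of $M$, and $M|_{\mathbb O}$ is its quantization.

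**Slices.** The completions at $y$ have decompositions, compatible with the Kazhdan grading,
$$\hat{\mathbf A}_\hbar=\hat{\mathbb W}_\hbar\,\hat\otimes\,\hat A_{y,\hbar},\qquad\hat M_\hbar=\mathbb C[[w]]\,\hat\otimes\,\hat M_{y,\hbar}.\tag{10}$$
Here $\hat{\mathbb W}_\hbar$ is the formal Weyl algebra in generators $w_i$ and $\hbar\partial_{w_i}$. The second factors are the completed Rees objects of a filtered quantization $A_y$ of $X_y$ and of a finitely generated $A_y$-module $M_y$. The functor $M\mapsto M_y$ is exact.

The ideal $I(Y_y)$ kills $\operatorname{gr}M_y$ away from $y$, so $M_y$ is a HC module. Applying (8) to its even part gives a finite-dimensional module $\Phi_y(M)$ over the corresponding algebra $\mathsf B_y=e_Y\Lambda e_Y$.

The vector space $\Phi_y(M)$ depends only on $M|_{\mathbb O}$. To see this, pull $M|_{\mathbb O}$ back to the preimage $\hat{\mathbb O}$ of $\mathbb O$ in $\operatorname{Spec}\hat{\mathcal O}_{\mathbf X,y}$. Its support is a disjoint union of pieces indexed by the branches $L_a$ of $Y_y$. On the piece indexed by $a$, take the sections of Kazhdan degree 0 that are killed by all $\partial_{w_i}$. By (10), these form the even part of $(M_y)_{(a)}$. Degree 1 gives the odd part.

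So a morphism $\phi:M|_{\mathbb O}\to N|_{\mathbb O}$ induces maps $\phi_a:(M_y)_{(a)}\to(N_y)_{(a)}$. By Lemma 7 it induces a linear map $\Phi_y(\phi)$. When the group of $X_y$ contains $-1$, the two parities of $M_y$ are independent modules, and we let $\Phi_y$ denote the direct sum of (8) applied to both. When the group has odd order, the even part suffices by §5.3.

**Theorem D.** *For HC modules $M,N$, restriction to $\mathbb O$ gives*
$$\operatorname{Hom}_{\overline{\mathrm{HC}}(\mathbf A,K)}(M,N)=\{\phi:M|_{\mathbb O}\to N|_{\mathbb O}\ :\ \Phi_y(\phi)\text{ is }\mathsf B_y\text{-linear for every }y\}.$$
*In particular, an irreducible HC module with full support is determined by $M|_{\mathbb O}$ together with the actions of the algebras $\mathsf B_y$ on the spaces $\Phi_y(M)$.*

When the boundary of $\mathbb O$ has codimension at least 4, there are no points $y$, and this is the full faithfulness theorem of [LY]. The idea of testing coherence on formal slices comes from [L2].

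*Proof.* Restriction to $\mathbb O$ is exact and kills only modules supported outside $\mathbb O$. So it is faithful on $\overline{\mathrm{HC}}$. The condition on $\phi$ is necessary by functoriality.

Suppose that $\phi$ satisfies the condition. After shifting a filtration, it is a graded morphism $M_\hbar|_{\mathbb O}\to N_\hbar|_{\mathbb O}$. Let $N'_\hbar\subset H^0(\mathbb O,N_\hbar)$ be the $\hbar$-saturation of the sum of the images of $M_\hbar$ and $N_\hbar$. It is graded and $K$-stable, and
$$N'_\hbar/\hbar\subset H^0(\mathbb O,\operatorname{gr}N).$$
We show that $N'_\hbar/\hbar$ is finitely generated.

*Step 1: a bound on each slice.* By Lemma 7 and §5.3, the maps $\phi_a$ come from a morphism $M_y\to N_y$ modulo finite-dimensional modules. Let $N'_y$ be the sum of the images of $M_y$ and $N_y$ in $\bigoplus_a(N_y)_{(a)}$. It contains the image of $N_y$ with finite codimension. The induced filtration on $N_y'$ is separated and has finite-dimensional terms. So it is bounded below, and it is good.

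Form the completed Rees module of $N'_y$ and tensor it with $\mathbb C[[w]]$. This gives a finitely generated $\hat{\mathbf A}_\hbar$-submodule
$$\mathcal L_y\subset H^0(\hat{\mathbb O},\hat N_\hbar)$$
containing the images of $M_\hbar$ and $N_\hbar$. It is $\hbar$-saturated, because $\operatorname{gr}N'_y\to\bigoplus_a(\operatorname{gr}N_y)[\psi_a^{-1}]$ is injective and remains injective after flat base change. Hence $N'_\hbar$ maps into $\mathcal L_y$.

*Step 2: bounded poles.* Let $j:\mathbb O\to\mathbf X$ be the inclusion, and let $I$ be the ideal of the complement. Let $\mathcal F$ be the image of $\operatorname{gr}N$ in $j_*j^*\operatorname{gr}N$. Each $\mathcal L_y/\hbar$ is finitely generated, so there is an $r$ with $I^r(\mathcal L_y/\hbar)\subset\hat{\mathcal F}_y$ for all the chosen points $y$. By faithful flatness of completion, $I^r(N'_\hbar/\hbar)\subset\mathcal F$ at $y$. By equivariance, the same holds along $Ky$.

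Let $\mathbf Y^1\subset\mathbf Y$ be the union of the $K$-orbits of codimension at most 1. We have shown that $N'_\hbar/\hbar$ consists of sections over $\mathbf Y^1$ of the sheaf $(\mathcal F:I^r)\subset j_*j^*\mathcal F$. This sheaf is coherent, since $I$ contains a nonzerodivisor on $\mathbf Y$. Its associated points are generic points of $\mathbf Y$, and $\mathbf Y\setminus\mathbf Y^1$ has codimension at least 2 in every component. The sections of such a sheaf over $\mathbf Y^1$ form a finitely generated module [EGA, §5.11]. So $N'_\hbar/\hbar$ is finitely generated.

*Step 3: conclusion.* The module $N'_\hbar$ is graded and $\hbar$-adically separated, so it too is finitely generated. Thus $N'=N'_\hbar/(\hbar-1)$ is a HC module with a good filtration, and $\operatorname{gr}N\to\operatorname{gr}N'$ is an isomorphism over $\mathbb O$. Hence $N\to N'$ is an isomorphism in $\overline{\mathrm{HC}}(\mathbf A,K)$. The map $M\to N'$ induces $\phi$.

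Finally, two irreducible modules with full support that are isomorphic in the quotient category are isomorphic. ∎
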